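\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cE{{\mathcal E}}
\def\cK{{\mathcal K}}
\def\cC{{\mathcal C}}
\def\cM{{\mathcal M}}
\def\Xr{X_{\rm reg}}
\def\tX{\tilde X}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title{Abelian fibrations and the standard conjectures for symplectic orbifolds with isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Grothendieck's standard conjectures for every projective irreducible symplectic orbifold with isolated singularities and $b_2\ge5$ that can be deformed to one with an abelian fibration. The dimension, the Picard number and the deformation type are otherwise arbitrary. The algebraic cycles come from Fourier--Mukai transforms along two abelian fibrations. We extend these transforms across every fiber that avoids the singular points, without any description of the degenerate fibers.
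\end{abstract}

\section{Introduction}

{\bf Generalities}.
An {\it irreducible symplectic orbifold} is a compact K\"ahler orbifold $X$, smooth in codimension $3$, whose smooth locus $\Xr$ is simply connected and has $H^0(\Omega^2)={\bf C}\sigma$ for a symplectic form $\sigma$. The smooth ones are the hyperk\"ahler manifolds. Only four series of manifolds are known, but there are many singular examples, starting with those of Fujiki (see \cite{FM}). In dimension four the singularities are always isolated.

Iliev and Ranestad \cite{IR} constructed an abelian (that is, Lagrangian) fibration on the Hilbert cube of a K3 surface of genus $9$ and described the group law on its fibers. Their motivation was the existence problem for such fibrations. For manifolds this problem is now solved: every nonzero nef isotropic line bundle defines a fibration \cite{EM}, \cite{OA}. It is therefore natural to ask what a fibration, and the group law on its fibers, say about the other members of the deformation class.

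We consider algebraic cycles. Let $X$ be projective of dimension $2n$, with an ample class $h$. The operator $L_h$ of multiplication by $h$ on $H^*(X,{\bf Q})$ has an ${\mathfrak{sl}}_2$-partner $\Lambda_h$ of degree $-2$. The {\it Lefschetz standard conjecture} says that $\Lambda_h$ is induced by an algebraic cycle on $X\times X$.

This was proved for manifolds of $K3^{[n]}$ type by Charles and Markman \cite{CM}, and for OG10 type by Hartlieb and Shah \cite{HS}. For Kummer type it follows from work of Foster and of Donovan, Wang and Zhang, see \cite{WW}. These proofs start from a description of one member of the class as a moduli space. The results of \cite{Vo} and \cite{ACLS} concern varieties that themselves carry a Lagrangian covering or fibration.

\medskip

{\bf The main result and a conjecture}.

\begin{theorem}\label{main}
Let $X$ be a projective irreducible symplectic orbifold with at most isolated singularities and $b_2(X)\ge5$. Assume that some deformation of $X$ has a Lagrangian fibration. Then the Lefschetz standard conjecture holds for $X$.
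\end{theorem}

By the formal arguments of \cite{Kl}, which only use Poincar\'e duality, hard Lefschetz and the Hodge--Riemann relations, we get:

\begin{corollary}
On any product of such orbifolds the K\"unneth projectors are algebraic, and homological and numerical equivalence coincide.
\end{corollary}

For manifolds the assumption on the fibration is automatic, by \cite{EM} and Meyer's theorem. The same results, applied to an equivariant deformation, verify it for terminalizations of symplectic quotients $W/G$ of hyperk\"ahler manifolds with $\dim H^2(W,{\bf Q})^G\ge5$.

We conjecture that the theorem holds for all irreducible symplectic orbifolds; this is of course a case of Grothendieck's conjectures. We do not reach that statement. Our last step needs the singular locus to be finite, and we say nothing about $b_2\le4$.

\medskip

{\bf The construction in brief}.
We deform $X$ until it has two fibrations. The difference map on the fibers gives a Fourier--Mukai kernel for each of them, and we compose the two kernels to a sheaf $\cE$ on $X\times X$. We then move $\cE$ along twistor lines and extract $\Lambda_h$ from its Chern character.

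Moving kernels along twistor lines is the method of Verbitsky, Buskin and Markman \cite{Ve}, \cite{Bu}, \cite{Ma}. Composing kernels along two transverse fibrations is an idea of Kapustka and Kapustka \cite{KK}, developed in \cite{HS}. The relation between Hochschild classes and dual Lefschetz operators is due to Taelman \cite{Ta}.

In those works the derived equivalences are available from the start. Here the kernels are at first known only in codimension one on the base. Three arguments make up for this. The Bianchi identity shows that one K\"unneth component of $c_2(\cE)$, which is visible in codimension one, already forces $\cE$ to be hyperholomorphic. The loci where the kernels could misbehave then become trianalytic, and turn out to be empty away from the singular points. Finally, the hard Lefschetz theorem shows that the fibers through the singular points contribute nothing to $\Lambda_h$.

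\medskip

{\bf Structure of the paper}.
Section 2 constructs the kernels in codimension one, and Section 3 computes the mixed part of $c_2(\cE)$. In Section 4 we show that $\cE$ is hyperholomorphic. This is used in Section 5 to extend the kernels across the degenerate fibers. Theorem \ref{main} is proved in Section 6.

\section{Two abelian fibrations and their kernels}

We assume $2n\ge4$, since surfaces satisfy the conjecture. Let $q$ be the Beauville--Bogomolov form, so that $\int a^{2n}=c_X(2n-1)!!\,q(a)^n$. We use the following facts about irreducible symplectic orbifolds with $b_2\ge5$.

\begin{itemize}
\item[(O1)] The period map is surjective on each component of the marked moduli space. Each K\"ahler class has a hyperk\"ahler metric and a twistor family. An integral $(1,1)$-class of positive square makes $X$ projective \cite{Me}.
\item[(O2)] If there is no wall divisor, the K\"ahler cone is the positive cone. Two marked orbifolds in one component are joined by twistor lines meeting at points with $\Pic=0$ \cite{MR}.
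\item[(O3)] The monodromy group has finite index in $O(H^2(X,{\bf Z}))$ \cite{BL}. The squares of primitive wall divisors are negative and bounded in a deformation class \cite{LMP}.
\item[(O4)] A nef class which is a parallel transport of the class of a Lagrangian fibration again defines a Lagrangian fibration \cite{OR}.
\item[(O5)] The Looijenga--Lunts--Verbitsky theorem holds \cite{FM}, \cite{Ti}. In particular ${\mathfrak{so}}(H^2)$ acts on $H^*(X)$ by derivations, extending the ${\mathfrak{su}}(2)$ of every hyperk\"ahler metric. The map $a\mapsto q(a)\Lambda_a$ extends to an equivariant linear map on $H^2$. It sends $\bar\sigma$ to a nonzero multiple of the contraction $\iota$ with $\sigma^{-1}$.
\end{itemize}

If $X$ is projective and $f:X\to B$ is a Lagrangian fibration, all fibers have dimension $n$ and the general one is an abelian variety in $\Xr$ \cite{Sc}. The sheaves $R^if_*\cO_X$ are torsion free by Koll\'ar's theorem. Hence
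\begin{equation}\label{sigmabar}
\bar\sigma\in H^2(X,\cO_X)\ \mbox{ vanishes on } f^{-1}(U)\mbox{ for every affine open }U\subset B .
\end{equation}
In particular every subvariety of a fiber is isotropic.

\begin{lemma}\label{two}
An orbifold as in Theorem \ref{main} has a projective deformation of Picard number two with two Lagrangian fibrations, whose K\"ahler cone is the positive cone.
\end{lemma}

\begin{proof}
Let $l$ be the class of a fibration on some deformation. Choose an integral isotropic class $e$ with $s=q(l,e)\ne0$. The lattice $N=\langle l,e\rangle^\perp$ is indefinite of rank $\ge3$. By (O3) there is an even $k>0$ such that the Eichler transvections defined by $e$ and $ka$ are monodromy operators for all $a\in N$.

Take a prime $p$ that does not divide $ks$ and exceeds the bound in (O3). There is an $a\in N\setminus pN$ with $q(a)<0$ and $p\mid q(a)$. The transvection sends $l$ to
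$$m=l+ska-\tfrac12 sk^2q(a)e .$$
Then $q(l,m)$ is positive and divisible by $p$, and $l,m$ are independent modulo $p$. So $q$ is divisible by $p$ on the primitive closure of $\langle l,m\rangle$.

By (O1) this closure is the N\'eron--Severi lattice of a projective deformation, with $l$ and $m$ on the boundary of the positive cone. It contains no wall divisor, and we conclude by (O2) and (O4).
\end{proof}

Until the last proof of the paper, $X$ denotes this deformation. Let $f:X\to B$ and $g:X\to B'$ be the fibrations. We rescale $l$ and $m$ to be pullbacks of very ample classes on $B$ and $B'$. Since $l+m$ is ample, $(f,g):X\to B\times B'$ is finite. Put
$$B^\flat=B\setminus f(\Sing X),\qquad X_f^\flat=f^{-1}(B^\flat).$$
All constructions for $f$ are also made for $g$.

The generic fiber $X_\eta$ of $f$ is a torsor under an abelian variety $A$, and $m$ defines a polarization $\varphi_m:A\to\hat A$. Fix a sufficiently divisible integer $M>0$, the same for $f$ and $g$. There is an ample line bundle $\hat L$ on $\hat A$ with $\varphi_{\hat L}\varphi_m=M$. Let $F$ be its Fourier--Mukai transform. By \cite{Mu}, $F$ is a simple bundle on $A$ and $\varphi_{\hat L}^*F$ is a sum of copies of $\hat L^{-1}$, so $F$ is slope stable. With $d=\chi(m|_{X_\eta})$ we have
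\begin{equation}\label{F}
\ch F=\frac{M^n}{d}e^{-m/M},\qquad \chi(F)=(-1)^n,\qquad t_{Ma}^*F\cong F\otimes\varphi_m(a)^{-1}.
\end{equation}
The bundle $F(z-x)$ on $X_\eta\times X_\eta$ is the kernel of an autoequivalence, because the Fourier--Mukai transform turns convolution with $F$ into tensor product with a shifted line bundle.

To extend this kernel we need a vanishing statement on degenerate fibers. Let $b\in B^\flat$, and let $V$ be a finite-dimensional space of local functions generating the maximal ideal of $b$. The Hamiltonian flows $g_\xi$, $\xi\in V$, commute and act fiberwise over a Stein neighborhood of $b$. Put $L_\xi=g_\xi^*\cO(m)\otimes\cO(-m)$. We have
$$g_\eta^*L_\xi\cong L_\xi,\qquad L_{\xi+\eta}\cong L_\xi\otimes L_\eta ,$$
since this holds on smooth fibers and $R^1f_*\cO_X$ is torsion free.

Let $a(b)$ be the smallest dimension of an orbit of $V$ in $X_b$. If $b$ is a general point of a subvariety $Y\subset B^\flat$, then generic smoothness on the strata of $f^{-1}(Y)$ gives $df(T_xX)\supset T_bY$ for all $x\in X_b$. Therefore
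\begin{equation}\label{orbit}
a(b)\ge\dim Y .
\end{equation}
We call a sheaf $E$ supported on $X_b$ {\it semi-homogeneous} if $g_{M\xi}^*E\otimes L_\xi\cong E$ for all $\xi$. The next argument follows an idea of Arinkin \cite{Ar}.

\begin{lemma}\label{gv}
Let $E,E'$ be semi-homogeneous. The set of $\xi\in V$ with $\Ext^*_X(E,E'\otimes L_\xi)\ne0$ lies in a countable union of affine subspaces of codimension $\ge a(b)$.
\end{lemma}

\begin{proof}
The operations $g_{M\xi}^*(-)\otimes L_\xi$ preserve Hilbert polynomials. They permute the Gieseker stable factors of a semi-homogeneous sheaf, and fix each of them because $V$ is connected. The sheaves $Tor_j^X(E,\cO_{X_b})$ are semi-homogeneous as well. So we may assume that $E,E'$ are stable sheaves on the scheme $X_b$, and compute $\Ext$ on $X_b$.

Let $G$ be the Zariski closure of the flows in ${\rm Aut}^0(X_b)$, a connected commutative group. On $G\times X_b$ consider the map $\mu(u,x)=u^Mx$ and the line bundle $\mathcal L$ with fibers $u^*\cO(m)\otimes\cO(-m)$. Moduli spaces of stable sheaves are separated and stable sheaves are simple. Hence
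$$\mu^*E\otimes{\mathcal L}\cong \cM_E\boxtimes E\quad\mbox{ for some }\cM_E\in\Pic G .$$
Suppose $\Ext^i(E,E'\otimes L_\xi)\ne0$. Comparing relative $\Ext$ sheaves over $G$ and taking determinants, we get $\cM_E\equiv\cM_{E'\otimes L_\xi}$ modulo torsion.

Let $A_0=Gx$ be a closed orbit in the support of $E'$. It is an abelian variety. Let $o:G\to A_0$ be the map $u\mapsto u^Mx$. Restricting the displayed isomorphism to $G\times\{x\}$ gives
$$\cM_{E'\otimes L_\xi}\equiv\cM_{E'}\otimes o^*L_\xi$$
modulo torsion. The kernel of $o^*$ on $\Pic A_0$ comes from the characters of $\ker o$, so it is countable. Thus $L_\xi|_{A_0}$ lies in a fixed countable set. Since $m$ is ample on $A_0$, the homomorphism $\xi\mapsto L_\xi|_{A_0}$ has rank $\ge a(b)$.
\end{proof}

\begin{corollary}\label{dim}
Let $Y$ be proper over an open subset of $B^\flat$, with fibers of dimension $n$. Let $\{\cP_y\}_{y\in Y}$ be a flat family of semi-homogeneous sheaves on the corresponding fibers of $f$. Assume that $V$ acts holomorphically on each $Y_b$ with $\cP_{\xi y}\cong\cP_y\otimes L_\xi$. Then
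$$\Gamma=\{(y,y'):\Ext^*_X(\cP_y,\cP_{y'})\ne0\}$$
has dimension $\le2n$.
\end{corollary}

\begin{proof}
The set $\{(y,y',\xi):(y,\xi y')\in\Gamma_b\}$ is isomorphic to $\Gamma_b\times V$. By the lemma its fibers over $Y_b\times Y_b$ have codimension $\ge a(b)$ in $V$. So $\dim\Gamma_b\le2n-a(b)$, and we apply (\ref{orbit}).
\end{proof}

\begin{proposition}\label{codim1}
There is a smooth open subset $B^\circ\subset B^\flat$, with complement of codimension $\ge2$, such that $F(z-x)$ extends to a Cohen--Macaulay sheaf $\cP$ on $X_f^\circ\times_{B^\circ}X_f^\circ$ inducing an autoequivalence of $D^b(X_f^\circ)$. Here $X_f^\circ=f^{-1}(B^\circ)$.
\end{proposition}

\begin{proof}
The translates of $F$ embed $X_\eta$ in the relative moduli space of semistable sheaves on the fibers of $f$. Since $\chi(F)=\pm1$, all semistable sheaves with this Hilbert polynomial are stable, and there is a universal family $\cP$. Let $Y$ be the closure of $X_\eta$, restricted to an open set $B^\circ$ over which its fibers have dimension $n$ and $a(b)\ge n-1$.

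By (\ref{F}) and separatedness, all $\cP_y$ are semi-homogeneous and the flows preserve $Y$. So $\dim\Gamma\le2n$. The non-Cohen--Macaulay locus of the pure sheaf $\cP_y$ has dimension $\le n-2$ and is invariant under the flows. Hence it is empty.

For $y\ne y'$, stability and Serre duality give $\Ext^i_X(\cP_y,\cP_{y'})=0$ unless $1\le i\le2n-1$. The Kodaira--Spencer maps $T_yY\to\Ext^1_X(\cP_y,\cP_y)$ are injective. These facts and the bound $\dim\Gamma\le\dim Y+1$ are the input of the intersection theorem argument of \cite[\S\S6--7]{BKR} (see also \cite[\S6]{BM}). It shows that $Y$ is smooth and that $\cP$ defines a fully faithful functor $D^b(Y)\to D^b(X_f^\circ)$.

The two adjoints of this functor differ by $\omega_Y$, and both are left inverses. So $\omega_Y$ is trivial and the adjoints agree. As $D^b(X_f^\circ)$ is indecomposable, the functor is an equivalence.

Both canonical bundles being trivial, the birational map $Y\dashrightarrow X_f^\circ$ is an isomorphism in codimension one. A relatively ample class on $Y$ corresponds to $\alpha l+\beta m$ with $\beta>0$, which is relatively ample on $X_f^\circ$. Hence $Y\cong X_f^\circ$.
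\end{proof}

We extend $\cP$ to $\Xr\times\Xr$ by direct image. The result is coherent, pure of dimension $3n$, and satisfies Serre's condition $S_2$. By a {\it kernel for $f$} we mean this sheaf or its transpose. The transpose also has the properties in Proposition \ref{codim1}, with $[-1]^*F$ in place of $F$.

\section{The second Chern class of the composite kernel}

Let $X_1,X_2,X_3$ be copies of $X$. Take a kernel $\cP$ for $f$ on $X_1\times X_2$ and a kernel $\cQ$ for $g$ on $X_3\times X_2$. The scheme
$$T=X_1\times_BX_2\times_{B'}X_3$$
is finite over $X_1\times X_3$. At smooth points of $X^3$ where $\cP$ and $\cQ$ are Cohen--Macaulay, they are Tor-independent and $\cP\otimes\cQ$ is Cohen--Macaulay of dimension $4n$. So $p_{13*}(\cP\otimes\cQ)$ is a vector bundle on $X_f^\circ\times X_g^\circ$. Let $r$ be its rank, and let $\cE$ be its reflexive extension to the orbifold $X_1\times X_3$.

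For a sheaf $E$ of positive rank write
$$\ch E={\rm rk}\,E\cdot e^{c_1(E)/{\rm rk}\,E}\cdot\kappa(E),\qquad \kappa(E)=1+\kappa_2(E)+\kappa_3(E)+\cdots .$$
Let $\delta$ be the component of $\kappa_2(\cE)$ in $H^2\otimes H^2$. It is a bilinear form on curve classes, and by means of $q$ also on $H^2$. Let $\psi$ be the isometry of $H^2(X,{\bf Q})$ that exchanges $l$ and $m$ and is $-1$ on $\langle l,m\rangle^\perp$.

\begin{proposition}\label{delta}
There is a constant $\lambda$ such that $\delta(a,b)=-\lambda\,q(\psi a,b)$.
\end{proposition}

Fix a projective resolution $\tX\to X$ which is an isomorphism over $\Xr$. Extend $\cP$ and $\cQ$ to coherent sheaves on $\tX\times_B\tX$ and $\tX\times_{B'}\tX$. On $H^*(\tX)$ put
$$P(x)=p_{2*}\big(\ch\cP\cdot p_1^*(x\td\tX)\big),$$
and define $Q$ in the same way. The operator $P$ commutes with $l$. Write $\rho_k=Mk-1$.

\begin{lemma}\label{P}
{\rm (a)} $l^nP(e^{km})=l^n\rho_k^ne^{-km/\rho_k}$.

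{\rm (b)} $P(\sigma e^{km})=-\rho_k^{n-1}\sigma+$ terms of higher degree.

{\rm (c)} $l^{n-1}P(m^n/n!)=l^{n-1}M^ne^\gamma(1+\kappa+\cdots)$, where $\gamma\in-m/M+{\bf Q}l$, and the class $\kappa\in H^4$ satisfies
$$\int\Big(\kappa+\frac{c_2(X)}{24}\Big)l^{n-1}m^{n-1}=0 .$$
\end{lemma}

\begin{proof}
On a smooth fiber, $P$ is convolution with $\ch F$. Completing the square, we find that it sends $e^{km}$ to $\rho_k^ne^{-km/\rho_k}$. For $t\in H^1$ it sends $te^{km}$ to $-\rho_k^{n-1}te^{-km/\rho_k}$. The first formula gives (a).

By Hodge type, the lowest term of $P(\sigma e^{km})$ is a multiple of $\sigma$. Over a small Zariski open set $U\subset B$, the operator $P$ preserves the Leray filtration and acts fiberwise on its graded pieces. The image of $\sigma$ in $H^1(U,R^1f_*{\bf C})$ is nonzero. Indeed, over a general curve $\sigma$ is a nonzero holomorphic form on a smooth projective variety, and such a form stays nonzero in the cohomology of Zariski open subsets. So the second formula gives (b).

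For (c), let $C\subset B^\circ$ be a general complete intersection curve, so that $X_C=f^{-1}(C)$ is smooth of class $l^{n-1}$. For $k\gg0$ the transform $V_k$ of $\cO(km)$ is a vector bundle on $X_f^\circ$. It has rank $\rho_k^n$, and
$$c_1(V_k)/\rho_k^n=-km/\rho_k+e_kl$$
for some $e_k\in{\bf Q}$. The equivalence is linear over $B^\circ$, so for all $i$
\begin{equation}\label{hom}
H^*\big(X_C,V_k^\vee\otimes V_j(il)\big)\cong H^*\big(X_C,\cO((j-k)m+il)\big).
\end{equation}
In particular the trace-free part $\End_0V_k(l)$ has no cohomology on $X_C$.

We now use Bott's vanishing argument. The kernel of $\sigma|_{X_C}$ is a foliation with tangent bundle $\cO(-l)^{n-1}$. Its conormal bundle $N\subset\Omega_{X_C}$ is symplectic of rank two. Since $H^1(X_C,\End_0V_k(l))=0$, the trace-free Atiyah class of $V_k$ comes from $H^1(\End_0V_k\otimes N)$. The Atiyah class of $N$ comes from $H^1(\End N\otimes N)$ because of Bott's partial connection, and $l$ comes from $H^1(N)$. As $\wedge^3N=0$, every monomial of complex degree $\ge3$ in $l$, $c_2(N)$ and the $\kappa_i(V_k)$ vanishes on $X_C$.

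On $X_C$ we also have $l^2=0$ and $c_2(N)=c_2(X)$. Therefore
$$\td X_C=1-\tfrac{n-1}2\,l+\tfrac1{12}c_2(X).$$
Put
$$D=\int l^nm^n,\qquad s_k=\int_{X_C}\Big(\kappa_2(V_k)+\frac{c_2}{24}\Big)m^{n-1},\qquad s=\int_{X_C}\frac{c_2}{24}\,m^{n-1}.$$
Take Euler characteristics in (\ref{hom}) with $i=0$. Using $m^{n+1}=0$ and $k/\rho_k-j/\rho_j=(j-k)/\rho_j\rho_k$, and dividing by $(j-k)^{n-1}/(n-1)!$, we obtain
$$\frac Dn(j-k)(e_j-e_k)+\rho_j\rho_k(s_j+s_k)=2s .$$
Since $\ch V_k$ is polynomial in $k$, this is an identity of rational functions. At $j=k$ it gives $s_k=s/\rho_k^2$. Now (c) follows by dividing $l^{n-1}P(e^{km})$ by $k^n$ and letting $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{delta}]
Consider the classes
$$x_0=\frac{l^nm^n}{n!},\quad x_1=\frac{l^{n-1}m^n}{n!},\quad x_2=\frac{l^nm^{n-1}}{(n-1)!}+\frac nMx_0,\quad x_3=\frac{\sigma\, l^{n-1}m^{n-1}}{(n-1)!}.$$
Define $y_0,\dots,y_3$ by exchanging $l$ with $m$ and replacing $\sigma$ by $\bar\sigma$. The classes $x_i\boxtimes y_j$ are supported inside $X_f^\circ\times X_g^\circ$. So Riemann--Roch gives
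$$G_{ij}:=\int\ch\cE\cdot(x_i\boxtimes y_j)=\int P(x_i)Q(y_j)\td\tX .$$
Since $x_0$ and $y_0$ are multiples of the point class, on the curve parts of $x_i$ and $y_j$ we have
$$r\,\delta(x_i,y_j)=G_{ij}-G_{i0}G_{0j}/G_{00}.$$

By Lemma \ref{P}, $P(x_i)=M^nl^{n-1}e^\gamma u_i$ up to terms that do not affect $G_{ij}$, where
$$u_0=l,\qquad u_1=1+\kappa,\qquad u_2=-lm/M^2,\qquad u_3=-\sigma/M .$$
The same holds for $Q(y_j)$, with classes $\gamma'$ and $\kappa'$. Write $\gamma+\gamma'=\alpha l+\beta m$. Then
$$(G_{ij})_{0\le i,j\le2}=M^{2n}D\begin{pmatrix}1&\beta&0\\ \alpha&\alpha\beta&-M^{-2}\\0&-M^{-2}&0\end{pmatrix},\quad G_{33}=M^{2n-2}\!\int\sigma\bar\sigma\, l^{n-1}m^{n-1},$$
and $G_{30}=G_{03}=0$. In $G_{11}$, the term $\kappa+\kappa'+c_2/12$ integrates to zero by (c).

Put $c=c_Xq(l,m)^{n-1}$. By the Fujiki relation, the curve parts of $x_1,x_2,x_3$ are $q$-dual to $cm$, $ncl$, $c\sigma$. Moreover $D=n!\,c\,q(l,m)$ and $\int\sigma\bar\sigma\, l^{n-1}m^{n-1}=(n-1)!\,c\,q(\sigma,\bar\sigma)$. With $\lambda=(n-1)!\,M^{2n-2}/rc$ we get
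$$\delta(l,m)=\delta(m,l)=0,\quad\delta(l,l)=\delta(m,m)=-\lambda q(l,m),\quad\delta(\sigma,\bar\sigma)=\lambda q(\sigma,\bar\sigma).$$
These values determine the Hodge class $\delta$, because the Hodge structure $\langle l,m\rangle^\perp$ is simple.
\end{proof}

\section{The composite kernel is hyperholomorphic}

We use the following results of Bando and Siu \cite{BS}. A Hermite--Einstein metric on a reflexive sheaf is required to be smooth on the locally free locus and to have square integrable curvature.

\begin{itemize}
\item[(B1)] A reflexive sheaf on a compact K\"ahler orbifold has such a metric if and only if it is polystable. In slope zero, its holomorphic sections are parallel.
\item[(B2)] A Hermitian holomorphic bundle with $L^2$ curvature, defined outside a closed set of locally finite Hausdorff measure in real codimension $4$, extends to a reflexive sheaf. If the metric is Hermite--Einstein, it is smooth wherever the extension is locally free.
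\end{itemize}

They are stated in \cite{BS} for manifolds. Statement (B2) is local and applies on orbifold charts. The proof of (B1) uses blow-ups that can be chosen equivariantly, local estimates, and the Donaldson heat flow, which is available on orbifolds \cite{Fa}. So it applies unchanged.

Verbitsky's criterion for a stable sheaf to be hyperholomorphic asks that all of $\kappa_2$ be $SU(2)$-invariant \cite{Ve}. We do not know the components of $\kappa_2(\cE)$ in $H^4\otimes H^0$ and $H^0\otimes H^4$, since they depend on the fibers over points of codimension two. The next lemma shows that they are not needed.

\begin{lemma}\label{bianchi}
Let $X_1,X_3$ be deformations of $X$ with hyperk\"ahler structures $I,J,K$. Let $E$ be a bundle with a unitary connection on the complement of an $I$-analytic subset $S\subset X_1\times X_3$ of codimension $\ge3$. Let $R$ be its trace-free curvature and $\delta$ the mixed part of $\kappa_2(E)$. Assume that

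{\rm (a)} $R$ is square integrable, of type $(1,1)$ for $I$, and $\Lambda_IR=0$;

{\rm (b)} $\delta(\omega_I^1,\omega_I^3)=\delta(\omega_J^1,\omega_J^3)$;

{\rm (c)} $\End_0E$ has no nonzero parallel section on almost every slice $\{x\}\times X_3$ and $X_1\times\{y\}$.

Then $R$ is of type $(1,1)$ for $J$, and hence for all induced complex structures.
\end{lemma}

\begin{proof}
The form $\tr(R\wedge R)$ is integrable. Its differential is a flat current of degree $5$ supported in real codimension $\ge6$, so it vanishes by Federer's support theorem. Since $H^4$ does not change on removing $S$, the form represents a fixed nonzero multiple of $\kappa_2(E)$. By (b), the integral of
$$\tr(R\wedge R)\wedge(\omega^1_L)^{2n-1}\wedge(\omega^3_L)^{2n-1}$$
is the same for $L=I$ and $L=J$.

Let $\alpha=\alpha_{11}+\alpha_{13}+\alpha_{33}$ be a component of $R$ in an orthonormal frame of ${\mathfrak{su}}(E)$, split according to the two factors. Up to a constant, its contribution to the integrand is
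$$2\,\Lambda_L\alpha_{11}\cdot\Lambda_L\alpha_{33}-|\alpha_{13}|^2+2|\alpha_{13}^{L-}|^2,$$
where $\alpha^{L-}$ is the part of type $(2,0)+(0,2)$ for $L$. By (a), this equals
$$-2(\Lambda_I\alpha_{11})^2-|\alpha_{13}|^2\ \mbox{ for }L=I,\qquad -|\alpha_{13}|^2+2|\alpha_{13}^{J-}|^2\ \mbox{ for }L=J .$$
The integrals agree, so the mixed curvature $R_{13}$ is of type $(1,1)$ for $J$.

Let $u,v$ be $J$-antiholomorphic coordinate fields on $X_1$, and let $w$ be one on $X_3$. We have shown that $R(v,w)=R(w,u)=0$. The Bianchi identity then gives $\nabla_wR(u,v)=0$. So on each slice $\{x\}\times X_3$, the section $s=R(u,v)$ of $\End_0E$ satisfies $\bar\partial_Js=0$. As $\Lambda_JR_{33}=0$, the K\"ahler identities give $\nabla^*\nabla s=0$, and $|s|$ is subharmonic away from $S$.

For almost every $x$, the section $s$ is square integrable and $S$ meets the slice in codimension $\ge3$. Cutting off in an $\epsilon$-neighborhood of $S$ produces an error $O(\epsilon^{-2}\epsilon^3\|s\|_{L^2})$. Hence $|s|$ is subharmonic on the whole compact slice, and therefore constant. So $s$ is parallel, and $s=0$ by (c). Thus $R_{11}$ is of type $(1,1)$ for $J$, and by symmetry so is $R_{33}$.
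\end{proof}

A closed set is {\it trianalytic} if it is analytic for both $I$ and $J$. Its singular locus is the set of points where it is not a $C^\infty$ submanifold, so it is again trianalytic. Its tangent spaces at smooth points are quaternionic. A quaternionic subspace is zero if it is isotropic, and is the whole space if it contains a Lagrangian subspace. This gives two rules:

\begin{itemize}
\item[(T1)] an isotropic trianalytic set is discrete;
\item[(T2)] a trianalytic subset of $X$ that contains a Lagrangian subvariety is $X$.
\end{itemize}

\begin{proposition}\label{hyper}
Let $\omega$ be a K\"ahler class on $X$ whose projection to $\langle l,m\rangle$ is a positive multiple of $l+\epsilon m$, with $\epsilon>0$ small. Give $X_1$ and $X_3$ the hyperk\"ahler structures defined by $(\omega,\sigma)$ and $(\psi\omega,\psi\sigma)$. Then $\cE$ is stable, and the trace-free curvature of its Hermite--Einstein metric is of type $(1,1)$ for all induced complex structures. The locus $S$ where $\cE$ is not locally free is trianalytic.
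\end{proposition}

\begin{proof}
The class $\psi\omega$ is K\"ahler by Lemma \ref{two}. On a general fiber $A\times A'$ of $f\times g$,
$$\cE|_{A\times A'}=\bigoplus_{z\in A\cap A'}\cP|_{A\times\{z\}}\boxtimes\cQ|_{A'\times\{z\}} .$$
The summands are stable of the same slope and pairwise non-isomorphic. Since $X_2$ is irreducible, monodromy permutes them transitively. So every subsheaf of $\cE$ of intermediate rank has strictly smaller slope on $A\times A'$.

Up to a positive factor, the slope for $(\omega,\psi\omega)$ is $(1-\epsilon)\mu_0+\epsilon\mu_1$. Here $\mu_0$ is the slope on $A\times A'$ and $\mu_1$ is the slope for the ample class $(l+m,l+m)$, both suitably normalized. On subsheaves of $\cE$, the values of $\mu_0$ are discrete and those of $\mu_1$ are bounded above. Hence $\cE$ is stable for small $\epsilon$.

We check the hypotheses of Lemma \ref{bianchi}. Condition (a) holds by (B1), and (b) by Proposition \ref{delta}. For general $x$, the restriction of $\cE_x$ to $X_g^\circ$ is the image under an equivalence of $\cP_x|_{X_g^\circ}$. The latter is a simple bundle on an abelian variety with a subset of codimension $\ge2$ removed. So $\cE_x$ is simple. The same holds for the other slices, which gives (c).

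For the last claim we argue as in \cite{Ve}. By (B2), the $J$-holomorphic bundle $\End\cE$ extends to a reflexive sheaf, singular along a $J$-analytic set $S_J\subset S$. Its connection is smooth outside $S_J$, and is still integrable for $I$ there. So the reflexive sheaf $\End\cE$ is locally free outside $S_J$. By Auslander and Goldman \cite[Theorem 4.4]{AG}, a reflexive module over a regular local ring is free if its endomorphism module is free. Hence $S=S_J$.
\end{proof}

\section{The kernels on the degenerate fibers}

\begin{theorem}\label{ext}
A kernel for $f$ is Cohen--Macaulay on $\Xr\times\Xr$ and induces an autoequivalence of $D^b(X_f^\flat)$. The same holds for $g$.
\end{theorem}

The first assertion will follow from two applications of the next lemma.

\begin{lemma}\label{spread}
Suppose that $\cP$ is not Cohen--Macaulay at $(x,z)\in\Xr\times\Xr$. Then $\{x\}\times X_3\subset S$. Moreover, there is a Lagrangian subvariety $L\subset X_2$ such that $\cP$ is not Cohen--Macaulay at any point of $\{x\}\times(L\cap\Xr)$.
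\end{lemma}

\begin{proof}
Let $y\in\Xr$ be such that $(y,z)$ lies in the support of $\cQ$, and suppose that $\cE$ is free at $(x,y)$. Choose $n$ local functions on $X_1$ making the germ of $X_1\times_BX_2$ finite over ${\bf C}^n\times X_2$, and do the same on $X_3$. Push $\cP$ and $\cQ$ forward along these maps, and pull the results back to the regular germ ${\bf C}^n\times X_2\times{\bf C}^n$. We get nonzero reflexive modules $N_1$ and $N_2$, and $N_1$ is not free.

The $S_2$-hull of $\cP\otimes\cQ$ at $(x,z,y)$ is a direct summand of the analytic stalk of $\cE$, so it is Cohen--Macaulay. This means that $(N_1\otimes N_2)^{\vee\vee}$ is free, say of rank $t$.

We work up to reflexive hulls. By the trace splitting, $N_1^\vee$ is a summand of $N_1^\vee\otimes N_2^\vee\otimes N_2\cong N_2^{\oplus t}$. So $\End N_1$ is a summand of the free module $(N_1\otimes N_2)^{\oplus t}$. By \cite{AG}, $N_1$ is free, a contradiction.

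The points $y$ considered fill an $n$-dimensional subset of a fiber of $g$. So the trianalytic set $\{y:(x,y)\in S\}$ contains a Lagrangian subvariety, and equals $X_3$ by (T2).

Now let $W\subset X_{f(x)}\cap\Xr$ be the set of $z'$ such that $\cP$ is not Cohen--Macaulay at $(x,z')$. If $\dim W<n$, a general fiber of $g$ avoids $W\cup\Sing X$. Then $\cE$ is free at $(x,y)$ for general $y$, which we have just excluded. So $\dim W=n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ext}]
Suppose that $\cP$ is not Cohen--Macaulay, and take $x$ and $L$ from the lemma. Form the composite kernel of the transpose of $\cP$ with $\cQ$, and let $S'$ be its singular set. The lemma, applied to the transpose, gives $\{z\}\times X_3\subset S'$ for all $z\in L\cap\Xr$. The set of all $z$ with this property is an intersection of slices of $S'$, so it is trianalytic. By (T2) it is all of $X$, which is absurd.

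Thus $\cP$, and likewise $\cQ$, is Cohen--Macaulay on $\Xr\times\Xr$. In particular both are flat over each factor, and
\begin{equation}\label{free}
\cE\mbox{ is locally free on }(X_f^\flat\times\Xr)\cup(\Xr\times X_g^\flat),
\end{equation}
where it equals the derived convolution of $\cP$ and $\cQ$.

The transpose of an equivalence is an equivalence. So from now on let $\cP$ be the universal family of Proposition \ref{codim1}.

\medskip

{\it Step 1. Corollary \ref{dim} applies to $\{\cP_x\}$, $x\in X_f^\flat$.}
Near a fiber, let $\cP'$ be one of the sheaves $(1\times g_{M\xi})^*\cP\otimes p_2^*L_\xi$ and $(g_\xi\times g_\xi)^*\cP$. Over $B^\circ$ we have $\cP'\cong\cP\otimes p_1^*N$ for a line bundle $N$, since the two families have the same classifying map. The reflexive hull of $p_{1*}{\mathcal Hom}(\cP,\cP')$ extends $N$ to a line bundle. The isomorphism then extends by the condition $S_2$.

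\medskip

{\it Step 2. For $x\in X_f^\flat$, there are only finitely many $x'$ with $\Hom(\cP_x,\cP_{x'})\ne0$.}
These points form a closed subvariety $W$ of $X_{f(x)}$. By the equivalence over $X_g^\circ$ and Hartogs' theorem,
$$\Hom(\cP_x,\cP_{x'})=H^0(\Xr,\cE_x^\vee\otimes\cE_{x'})\quad\mbox{ for all }x'\in X_f^\flat .$$
The connection on $\cE_x^\vee\otimes\cE_{x'}$ is integrable and Hermite--Einstein of slope zero for both $I$ and $J$. Its curvature is square integrable. Indeed, almost all slices of $\cE$ have the same energy by Chern--Weil theory, and Fatou's lemma bounds the energy of the others. By (B1) and (B2), the $I$-holomorphic, the parallel and the $J$-holomorphic sections coincide.

Locally in $x'$ these bundles form a $J$-holomorphic family, which extends coherently across $\Sing X$ by (B2). The dimension of the space of sections on $\Xr$ is therefore a $J$-constructible function of $x'$. To see this, take the reflexive extension over any irreducible analytic set of parameters and use generic base change. So the closed set $W$ is trianalytic, and it is finite by (T1).

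\medskip

{\it Step 3. The functor $\Phi$ defined by $\cP$ on $D^b(X_f^\flat)$ is an equivalence.}
Its left and right adjoints agree. Let $\cK$ be the kernel of $\Phi^R\Phi$. The composite $\cO_\Delta\to\cK\to\cO_\Delta$ of the unit and the counit is a scalar, which is nonzero by Proposition \ref{codim1}. So $\cK=\cO_\Delta\oplus\cK'$, where $\cK'$ is supported over $B^\flat\setminus B^\circ$.

The fibers of $\cK$ are the groups $\Ext^*(\cP_{x'},\cP_x)$. Hence $\cK'$ is locally a complex of free modules in degrees $0,\dots,2n$. By Step 1 its support has dimension $\le2n$.

Suppose that $\Sigma$ is a component of this support. By the new intersection theorem $\dim\Sigma=2n$. By the acyclicity lemma, at the generic point of $\Sigma$ the cohomology of $\cK'$ is concentrated in degree $2n$. Serre duality then gives $\Hom(\cP_x,\cP_{x'})\ne0$ on $\Sigma$. But both projections of $\Sigma$ have dimension $\le2n-2$, which contradicts Step 2.

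So $\cK'=0$ and $\Phi$ is fully faithful. It is an equivalence as in Proposition \ref{codim1}.
\end{proof}

\section{The dual Lefschetz operator}

By (\ref{free}), the set $S\cap(\Xr\times\Xr)$ lies in finitely many products of two fibers, so it is finite by (T1). Hence there is a finite set $Z\supset\Sing X$ such that $\cE$ is a vector bundle on $X^*\times X^*$, where $X^*=X\setminus Z$.

The image of $H^*(\tX)$ in $H^*(X^*)$ is $\bar H=H^*(X)/H^{4n}(X)$. We regard $\kappa(\cE)$ and $\kappa(\cE^\vee)$ as elements of $\bar H\otimes\bar H$. For $a\in H^2(X_3)$, consider the product $X_1\times X_3\times X_1$ with its three projections numbered in order, and put
$${\bf A}(a)=p_{13*}\big(p_{12}^*\kappa(\cE)\cdot p_{32}^*\kappa(\cE^\vee)\cdot p_2^*(a\td X)\big)\in\bar H\otimes\bar H .$$
This is well defined because $a$ kills $H^{4n}$. For $j<0$, the component of degree $4n+j$ lifts uniquely to $H^*(X\times X)$. It defines an operator ${\bf A}_j(a)$ of degree $j$ on $H^*(X)$.

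\begin{lemma}\label{equiv}
The map $a\mapsto{\bf A}(\psi a)$ is ${\mathfrak{so}}(H^2)$-equivariant.
\end{lemma}

\begin{proof}
The bundle $\cE^{\otimes r}\otimes\det\cE^{-1}$ has Chern character $r^r\kappa(\cE)^r$. By Proposition \ref{hyper} and (B2), it extends to a coherent sheaf for every induced complex structure. So $\kappa(\cE)$ is a Hodge class for all of them, and is therefore invariant under the diagonal ${\mathfrak{su}}(2)$.

As $\omega$ varies in an open set, these subalgebras generate ${\mathfrak{so}}(H^2)$, acting on the second factor through conjugation by $\psi$. The class $\td X$ is invariant as well.
\end{proof}

\begin{proposition}\label{Lambda}
There is a constant $c\ne0$ such that ${\bf A}_{-2}(\psi a)=c\,q(a)\Lambda_a$ whenever $q(a)\ne0$.
\end{proposition}

\begin{proof}
The representation $H^2$ is irreducible. By Lemma \ref{equiv} and (O5), it is enough to show that ${\bf A}_{-2}(\bar\sigma)$ is a nonzero multiple of $\iota$.

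For a perfect complex $\cK$ on a smooth variety and $\varepsilon\in\Ext^2(\cK,\cK)$, put
$$\ch(\cK,\varepsilon)=\tr\big(\varepsilon\circ\exp(-{\rm At}\,\cK)\big)\in\bigoplus_pH^{p+2}(\Omega^p).$$
This class is compatible with restriction to open sets and is cyclic in $\varepsilon$. It satisfies Riemann--Roch for projections, by the compatibility of integral transforms with Hochschild homology \cite{MS}.

\medskip

{\it Step 1. ${\bf A}(\bar\sigma)$ as a trace.}
On $\tX$, let $\Phi_f$ be the functor from the first copy to the second defined by $\cP$. Let $\Phi_g$ be the functor from the second to the third defined by $\cQ$. Let $\cC$ be the kernel of $\Phi=\Phi_g\Phi_f$, and let $\cK$ be the kernel of $\Phi^R\Phi$. The class $\bar\sigma\in H^2(\tX_3,\cO)$ induces $\varepsilon\in\Ext^2(\cK,\cK)$.

On $X^*\times\tX$, the complexes $\cC$ and $\cE$ agree outside finitely many fibers of $g$. Cycle classes supported there are killed by $\bar\sigma$, by (\ref{sigmabar}). So Riemann--Roch gives, in $\bar H\otimes\bar H$,
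\begin{equation}\label{trace}
\ch(\cK,\varepsilon)=r^2e^{\theta}{\bf A}(\bar\sigma)
\end{equation}
for a class $\theta$ of degree two.

\medskip

{\it Step 2. Removing $g$.}
Let $\cK_g$ be the kernel of $\Phi_g^R\Phi_g$. Let $u:\cO_\Delta\to\cK_g$ be the unit, and let $\varepsilon_g:\cK_g\to\cK_g[2]$ be induced by $\bar\sigma$.

By Theorem \ref{ext}, the cone of $u$ is supported over the finite set $g(\Sing X)$. This set has an affine neighborhood, over which $\varepsilon_g$ vanishes by (\ref{sigmabar}). So the composite of $\varepsilon_g$ with the map to the cone is zero. Thus $\varepsilon_g=u\varepsilon'$ for some $\varepsilon':\cK_g\to\cO_\Delta[2]$.

Put $\pi=\varepsilon'u\in HH^2(\tX_2)$. It induces an endomorphism $\pi_f$ of degree two of the kernel $\cK_f$ of $\Phi_f^R\Phi_f$. By cyclicity,
$$\ch(\cK,\varepsilon)=\ch(\cK_f,\pi_f).$$

\medskip

{\it Step 3. The leading term.}
By Theorem \ref{ext}, $\cK_f\cong\cO_\Delta$ on $X_f^\flat\times\tX$ and on $\tX\times X_f^\flat$. There $\pi_f$ is a class in $HH^2(X_f^\flat)$. By Hartogs' theorem its bivector part is $\beta=c'\sigma^{-1}$ for a constant $c'$.

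We claim that $c'\ne0$. The class $\pi_f$ acts on $\cO_x$ by $\beta(x)\in\Ext^2(\cO_x,\cO_x)$. Since $u\pi=\varepsilon_gu$, the functor $\Phi$ sends this class to $\bar\sigma\cdot{\rm id}_{\cC_x}$. Its trace $r\bar\sigma$ is nonzero, which proves the claim.

The class $\ch(\cO_\Delta,\pi_f)$ lifts to local cohomology along $\Delta$, which starts in degree $2n$. So it has no component of total degree below $4n-2$. Its component in $H^{2n}_\Delta(\Omega^{2n-2})$ is a section of a sheaf, and can be computed locally with the Koszul complex. Up to a nonzero constant, it is the contraction of the current $[\Delta]$ with $\beta$. As a correspondence it acts by contraction with $\beta$.

Every class in $l\cdot H^*(X)$ has a Dolbeault representative with compact support in $X_f^\flat$. Consider the components of $\ch(\cK,\varepsilon)$ as operators, composed with $L_l$ on either side. We conclude that those of degree $<-2$ vanish, and that the one of degree $-2$ agrees with $r^2c''\iota$ for a constant $c''\ne0$.

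\medskip

{\it Step 4. The fibers through the singular points.}
Suppose that ${\bf A}_j(\bar\sigma)\ne0$ for some $j<-2$, and let $\zeta$ be the lowest such component. If there is none, let $\zeta={\bf A}_{-2}(\bar\sigma)-c''\iota$. In both cases (\ref{trace}) and Step 3 give
$$L_l\,\zeta=\zeta\,L_l=0 .$$
By Lemma \ref{equiv} and (O5), $\zeta$ commutes with ${\mathfrak{so}}(H^{1,1})$. This algebra acts irreducibly on $H^{1,1}$, so also $L_\omega\zeta=\zeta L_\omega=0$ for a K\"ahler class $\omega$.

By hard Lefschetz, $\zeta$ vanishes in degrees $>2n$ and takes values in degrees $\ge2n$. Since $\zeta$ lowers the degree, it is zero. So the first case does not occur, and ${\bf A}_{-2}(\bar\sigma)=c''\iota$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X'$ be any projective deformation of $X$, with an ample class $h$. Take $\omega$ as in Proposition \ref{hyper}, with $\epsilon$ irrational. Its twistor line then contains points with $\Pic=0$. By (O2), we can continue it by a chain of twistor lines, meeting at such points, until we reach $X'$.

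We move $X_1$ along this chain. At each vertex we use the new K\"ahler class on the first factor and its image under $\psi$ on the second. The second factor also has $\Pic=0$ there, so this image is K\"ahler. The underlying $C^\infty$ orbifolds do not change, and $\psi$ remains a Hodge isometry.

Let $E$ be the $C^\infty$ bundle underlying $\cE$ on $X^*\times X^*$. We claim that for each line of the chain, $E$ has a unitary connection that satisfies the hypotheses and the conclusion of Lemma \ref{bianchi}. For the first line this is Proposition \ref{hyper}.

Suppose the claim holds up to some vertex. There $\End E$ extends to a reflexive sheaf of algebras, which is polystable for the old K\"ahler class. All slopes vanish at a vertex, so it is polystable for the new class too. The multiplication is parallel for the new Hermite--Einstein connection, by (B1). The holonomy of this connection is therefore a relatively compact subgroup of $PGL_r$. So the connection comes from a unitary connection on $E$ satisfying (a).

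Condition (b) holds by Proposition \ref{delta}. A parallel section of $\End_0E$ on a slice is holomorphic, hence parallel for the old connection. This gives (c). Lemma \ref{bianchi} now proves the claim.

The chain ends at a product $X'\times Y'$. The class $\psi h$ is a rational $(1,1)$-class of positive square, so $Y'$ is projective. By (B2) and GAGA, $E^{\otimes r}\otimes\det E^{-1}$ extends to an algebraic coherent sheaf on $X'\times Y'$. Taking an $r$-th root of its Chern character, we see that $\kappa(E)$ and $\kappa(E^\vee)$ lift to algebraic classes on $X'\times Y'$.

The classes $\psi h$ and $\td Y'$ are algebraic as well. Hence ${\bf A}_{-2}(\psi h)$ is an algebraic correspondence on $X'$. Proposition \ref{Lambda} is an identity in the cohomology ring, which is constant along the chain. Therefore
$$\Lambda_h=\frac{1}{c\,q(h)}\,{\bf A}_{-2}(\psi h)$$
is algebraic.
\end{proof}

\end{document}
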